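\documentclass{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{problem}{Problem}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cR}{\mathcal{R}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\str}{str}
\DeclareMathOperator{\Cp}{Cap}

\begin{document}

\title[Periodic orbits of every large period]{Every endomorphism of $\PP^k$ has periodic orbits of every period $M\geq M_0(k)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

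\begin{abstract}
Let $f$ be a holomorphic endomorphism of $\PP^k$ of degree $d\geq2$. Counted with multiplicity, $f^M$ has about $d^{kM}$ fixed points. Nevertheless $f$ may have no orbit of period $M$, because such orbits can be hidden at periodic points of smaller period.

For $k=1$, a theorem of I.~N.~Baker says that this never happens when $M\geq4$. For $k\geq 2$, each $f$ is known to miss only finitely many periods, with a bound that depends on $f$.

We prove a bound that depends on the dimension alone. There are explicit constants $M_0(k)$ and $c(k)>0$ such that, for all $M\geq M_0(k)$, every endomorphism of $\PP^k$ of every degree $d\geq2$ has at least $c(k)d^{kM}$ distinct simple periodic points of exact period $M$.
\end{abstract}

\maketitle

\section{Introduction and the main theorem}\label{S1}

Let $\End_d(\PP^k)$ be the set of holomorphic self-maps of the complex projective space $\PP^k$ of algebraic degree $d$. We always assume $k\geq1$ and $d\geq2$. The word \emph{period} means exact period. A fixed point $x$ of a map $g$ is \emph{simple} if $1$ is not an eigenvalue of $Dg(x)$, and \emph{repelling} if all eigenvalues have modulus greater than $1$. A point of period $M$ of $f$ is called simple if it is a simple fixed point of $f^M$.

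Consider first a rational function $f$ of degree $d$. The equation $f^M(z)=z$ has $d^M+1$ solutions with multiplicity, and one expects most of them to have period $M$. However, if the multiplier at a fixed point is a primitive $M$-th root of unity, then some orbits of period $M$ have collapsed onto that point, and they reappear only after a perturbation. Such orbits are said to be \emph{hidden}. Orbits can be hidden in the same way at a point whose period is any proper divisor of $M$, and it can happen that all orbits of period $M$ are hidden. Baker showed that this is rare.

\begin{theorem}[Baker \cite{Ba}]\label{Baker}
If $M\geq2$ and $f\in\End_d(\PP^1)$ has no point of period $M$, then $(d,M)$ is one of $(2,2)$, $(2,3)$, $(3,2)$, $(4,2)$. In particular every rational function of degree at least two has orbits of every period $M\geq4$.
\end{theorem}

The reason is that each cycle of parabolic petals attracts a critical point, so that few orbits can be hidden.

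In several variables, hidden orbits have been studied locally. By Shub and Sullivan \cite{SS}, Chow, Mallet-Paret and Yorke \cite{CMY}, and Zhang \cite{Z1}, a holomorphic germ $g$ for which the origin is an isolated fixed point of $g^M$ hides an orbit of period $M$ there exactly when its linear part has a point of period $M$. In \cite{Z2} Zhang found the linear parts in dimension two that force two hidden orbits. The possible numbers of hidden orbits are studied further in \cite{Go,QQ}. These results give no upper bound for the number of orbits hidden by a global map. Counting critical points gives none either, since an endomorphism of $\PP^2$ can have infinitely many parabolic cycles (Example \ref{E2}).

For a single map, much is known. Periodic points are Zariski dense \cite{Fa}, there are points of arbitrarily large period \cite{Hu}, and the equidistribution theorem of Briend and Duval contains the following statement.

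\begin{theorem}[Briend--Duval \cite{BD}]\label{BD}
For each $f\in\End_d(\PP^k)$, the number of repelling fixed points of $f^m$ is $(1+o(1))d^{km}$ as $m\to\infty$.
\end{theorem}

De Th\'elin, Dinh and Kaufmann \cite{DDK} proved that the error is exponentially small. So each $f$ misses finitely many periods. But the constants in these theorems depend on $f$, the space of maps is not compact even modulo conjugacy, and for every $M$ there are maps of degree $d$ that hide orbits of period $M$. We know of no earlier bound on the missing periods that holds for all maps, even for one fixed pair $(k,d)$ with $k\geq2$. This leads to the following question.

\begin{problem}\label{P1}
Is there a period beyond which no endomorphism of $\PP^k$ can hide all of its orbits? If so, how many orbits must remain visible?
\end{problem}

Our main theorem answers both parts, with constants that do not depend even on the degree.

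\begin{theorem}\label{Main}
Let $k\geq1$, and put $M_0=2^{32(k+1)}$ and $c=2^{-kM_0}$. For every $d\geq2$, every $f\in\End_d(\PP^k)$ and every $M\geq M_0$, the map $f$ has at least
\[
c\,d^{kM}
\]
distinct simple periodic points of period $M$.
\end{theorem}

Since $f^M$ has at most $2d^{kM}$ fixed points, the order of magnitude is optimal in both $d$ and $M$. The theorem also gives a uniform and effective form of the Zariski density of periodic points.

\begin{corollary}\label{C1}
Let $f\in\End_d(\PP^k)$ and $M\geq M_0$, and let $H$ be a hypersurface of degree at most $2^{-k}c\,d^M/M$. Then $f$ has at least $\frac c2d^{kM}$ simple points of period $M$ whose orbits do not meet $H$. In particular, a polynomial self-map of $\C^k$ of degree at least two that extends holomorphically to $\PP^k$ has orbits in $\C^k$ of every period $M\geq(k+1)M_0$.
\end{corollary}

The bound on the degree of $H$ is sharp up to the factor $2^{-k}c/M$, because all fixed points of $f^M$ lie on a hypersurface of degree $d^M+1$. The consequence for the numbers of hidden orbits is Corollary \ref{C2} below.

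\begin{remark}
(1) Theorem \ref{Main} holds over any algebraically closed field of characteristic zero, since a map is defined over a subfield that embeds in $\C$. It fails in positive characteristic (Example \ref{E3}).

(2) For $M\geq M_0$, the space of endomorphisms with a marked orbit of period $M$ (see \cite{DS}) maps onto $\End_d(\PP^k)$. It still does so if the marked orbit is required to be simple.

(3) We have not tried to optimize $M_0$ or $c$. One part of Theorem \ref{Baker} is not extended here: for $k\geq2$ and a fixed $M$ with $2\leq M<M_0$, we do not know whether the period $M$ can be missing in infinitely many degrees $d$.
\end{remark}

The idea of the proof is as follows. A weighted sum of a test polynomial over the simple fixed points of $f^M$ equals the supertrace of an operator on a vector space whose dimension depends only on $k$. These operators form a representation of a graded algebra. Its irreducible factors can be separated by words of bounded length, and this is the source of the uniformity. The difficulty is that factors which are proportional to one another might cancel for the given $M$. We exclude this using one repelling orbit whose period $m$ is very large and depends on $f$. A character of $\C^*$ carries the information from the period $m$ back to the period $M$.

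Two ingredients are adapted from earlier work. The trace formula is a form of the Woods Hole formula \cite{AB}; for related uses of transfer operators and of that formula in one variable, see \cite{LSY,Ta}. The separation of irreducible factors follows the quantum Wielandt inequality \cite{SPWC} and the theory of periodic matrix product states \cite{DCSP}, and our proof of it uses Razmyslov's identity for the Capelli polynomial \cite{Ra}. We prove the versions that we need.

Section \ref{S2} restates the theorem in terms of hidden orbits and gives examples. Section \ref{S3} collects facts about residues, Section \ref{S4} introduces the transfer operators, and Section \ref{S5} contains the representation theory. The main theorem is proved in Sections \ref{S6} and \ref{S7}.

\section{Hidden orbits via Dold's indices and some examples}\label{S2}

Write $\mu_g(x)$ for the index of an isolated fixed point $x$ of a holomorphic map $g$, that is, the number of solutions of $g(u)-u=y$ near $x$ for a small regular value $y$. It equals $1$ exactly when $x$ is simple. Let $\Pi(M)$ be the set of primes dividing $M$, and for $\tau\subset\Pi(M)$ let $M:\tau$ be $M$ divided by the product of the primes in $\tau$. The local Dold index \cite{Do} is
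\[
P_M(g,x)=\sum_{\tau\subset\Pi(M)}(-1)^{\#\tau}\mu_{g^{M:\tau}}(x),
\]
and $\mathcal O_M(g,x)=P_M(g,x)/M$ is the number of orbits of period $M$ hidden at $x$; see \cite{Z1,Z2}.

For $f\in\End_d(\PP^k)$ the fixed points of $f^m$ are isolated, and by B\'ezout's theorem the sum of their indices is
\begin{equation}\label{count}
\nu_m=1+d^m+\dots+d^{km}\leq2d^{km}.
\end{equation}
Put $\mathcal N_M=\frac1M\sum_{\tau\subset\Pi(M)}(-1)^{\#\tau}\nu_{M:\tau}$. This is the number of orbits of period $M$ of any map whose periodic points are simple for all iterates, such as $[x_0^d:\dots:x_k^d]$. Hence $\mathcal N_M\leq 2d^{kM}/M$.

If $x$ has period $m$ dividing $M$, then $x$ is fixed by $f^{M:\tau}$ exactly when $\tau\subset\Pi(M/m)$. So $x$ contributes $P_{M/m}(f^m,x)$ to $M\mathcal N_M$. Therefore
\begin{equation}\label{split}
\mathcal N_M=\mathcal H_M(f)+\frac1M\sum_{x\text{ of period }M}\mu_{f^M}(x),
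\end{equation}
where
\[
\mathcal H_M(f)=\sum_{m|M,\ m<M}\ \frac1m\sum_{x\text{ of period }m}\mathcal O_{M/m}(f^m,x)
\]
is the total number of orbits of period $M$ hidden at orbits of smaller period. By (\ref{split}), Theorem \ref{Main} has the following consequence.

\begin{corollary}\label{C2}
For all $d\geq 2$, $f\in\End_d(\PP^k)$ and $M\geq M_0$, we have $\mathcal H_M(f)\leq(1-c/2)\,\mathcal N_M$.
\end{corollary}

\begin{example}\label{E1}
For $f(z)=z^2-z$ we have $f^2(z)-z=z^3(z-2)$. Thus $\mathcal H_2(f)=\mathcal O_2(f,0)=1=\mathcal N_2$, and $f$ has no orbit of period $2$.
\end{example}

\begin{example}\label{E2}
The map $g(z,w)=(z^2-z,w^2)$ extends to $\PP^2$. Let $m$ be odd, let $\zeta$ be a root of unity of period $m$ under squaring, and put $x=(0,\zeta)$. The first component of $g^{2m}$ is $z-2mz^3+\cdots$. Hence $\mu_{g^m}(x)=1$, $\mu_{g^{2m}}(x)=3$ and $\mathcal O_2(g^m,x)=1$. So $g$ hides at least $(1+o(1))2^m/m$ orbits of period $2m$, and it has infinitely many parabolic cycles.
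\end{example}

\begin{example}\label{E3}
In characteristic $p$, let $f(z)=z+z^p$ and $M=p^j$ with $j\geq1$. Then $f^M(z)=z+z^{p^M}$. So $f$ has no orbit of period $p^j$ for any $j\geq1$.
\end{example}

\section{Some basic results on fixed points and residues}\label{S3}

The results of this section are classical or are simple variants of classical facts; compare \cite[Chapter 5]{GH}.

\begin{lemma}\label{Bez}
Let $f\in\End_d(\PP^k)$ and let $H$ be a hypersurface of degree $e$. At most $me(d^m+1)^{k-1}$ fixed points of $f^m$ have an orbit that meets $H$.
\end{lemma}

\begin{proof}
Write $f^m=[G_0:\dots:G_k]$. Its fixed points form a finite set, which is cut out by the forms $x_iG_j-x_jG_i$ of degree $d^m+1$. So $k-1$ general combinations of these forms cut $H$ in a finite set, which has at most $e(d^m+1)^{k-1}$ points. Each orbit in question has at most $m$ points.
\end{proof}

From now on $n=k+1$, $R=\C[x_1,\dots,x_n]$, and $R_e$ is the space of homogeneous polynomials of degree $e$. A \emph{nondegenerate map of degree $\delta$} is a map $G=(G_1,\dots,G_n)$ of $\C^n$ with $G_i\in R_\delta$, $\delta\geq2$ and $G^{-1}(0)=\{0\}$. The Hilbert series of $R/(G_1,\dots,G_n)$ is $(1+t+\dots+t^{\delta-1})^n$, and so
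\begin{equation}\label{Mac}
R_e=G_1R_{e-\delta}+\dots+G_nR_{e-\delta}\qquad\text{for }e>n(\delta-1).
\end{equation}

For a proper polynomial map $H:\C^n\to\C^n$ put $J_H=\det DH$. For $P\in R$ and a regular value $y$ put
\[
T_HP(y)=\sum_{H(x)=y}\frac{P(x)}{J_H(x)}.
\]

\begin{lemma}\label{T}
The function $T_HP$ is a polynomial, and
\[
T_H\big((Q\circ H)P\big)=Q\,T_HP,\qquad T_{H'\circ H}=T_{H'}T_H.
\]
If $G$ is nondegenerate of degree $\delta$ and $P\in R_e$, then $T_GP$ is homogeneous of degree $(e-n(\delta-1))/\delta$. It vanishes unless this number is a nonnegative integer.
\end{lemma}

\begin{proof}
The function $T_HP$ is rational, being a field trace. By the Cauchy--Schwarz inequality and the change of variables formula it is locally square integrable, so it has no poles. The two identities follow from the definition and the chain rule. Finally, $T_GP(t^\delta y)=t^{e-n(\delta-1)}T_GP(y)$.
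\end{proof}

Let $[y^\alpha]$ denote the coefficient of the monomial $y^\alpha$. For a nondegenerate $G$ put
\[
t_G(P)=\sum_\alpha\,[y^\alpha]\,T_G(Px^\alpha).
\]
By Lemma \ref{T} only finitely many terms are nonzero.

\begin{lemma}\label{trace}
For every $P\in R$,
\[
t_G\big(P\det(DG-I)\big)=\sum_{G(x)=x}\mu_G(x)P(x).
\]
\end{lemma}

\begin{proof}
The map $H=G-\mathrm{id}$ is proper. We claim that $t_G(P)=T_HP(0)$ for all $P$.

Both sides vanish on the ideal generated by the $G_i-x_i$. For the right side this follows from Lemma \ref{T}. For the left side, that lemma gives $T_G(G_iPx^\alpha)=y_iT_G(Px^\alpha)$, so $t_G(G_iP)=t_G(x_iP)$ by a shift of the index $\alpha$. By (\ref{Mac}) we may therefore assume $\deg P\leq n(\delta-1)$.

Then only $\alpha=0$ contributes to $t_G(P)$. Thus $t_G(P)$ is the constant $T_GP^*$, where $P^*$ is the component of $P$ of degree $n(\delta-1)$. Let $y$ be a regular value of $G$. The solutions of $H(x)=s^\delta y$ are the points $su$ with $G(u)-s^{1-\delta}u=y$, and as $s\to\infty$ these $u$ tend to the distinct points of $G^{-1}(y)$. Hence $T_HP(s^\delta y)\to T_GP^*$. A polynomial in $s$ with a finite limit is constant, so $T_HP(0)=T_GP^*$. This proves the claim.

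Finally $T_H(PJ_H)(y)=\sum_{H(x)=y}P(x)$, and we let $y\to0$ through regular values.
\end{proof}

\begin{lemma}\label{repro}
Let $G$ be nondegenerate of degree $\delta$, let $0\leq e<\delta$, and let $x\neq0$. There is $Q\in R_{n(\delta-1)-e}$ such that
\[
T_G(QP)(G(x))=P(x)
\]
for every homogeneous $P$ whose degree is congruent to $e$ modulo $\delta$.
\end{lemma}

\begin{proof}
Write $G_i(u)-G_i(x)=\sum_j\Delta_{ij}(u,x)(u_j-x_j)$ with $\Delta_{ij}$ homogeneous of degree $\delta-1$ in $(u,x)$. Let $\Delta=\det(\Delta_{ij})$ be the B\'ezoutian. Then $\Delta(x,x)=J_G(x)$, and $\Delta(u,x)=0$ if $G(u)=G(x)$ and $u\neq x$. So
\[
T_G\big(\Delta(\cdot,x)P\big)(G(x))=P(x)
\]
whenever $G(x)$ is a regular value, and hence for all $x$.

Fix $x\ne0$, and let $\Delta_j$ be the component of $\Delta(\cdot,x)$ of degree $j$, where $j\leq n(\delta-1)$. By Lemma \ref{T}, $T_G(\Delta_jP)=0$ unless $j=n(\delta-1)-e-i\delta$ for an integer $i$. Since $e<\delta$, necessarily $i\geq0$. Choose a linear form $\lambda$ with $\lambda(G(x))=1$ and take
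\[
Q=\sum_{i\geq0}(\lambda\circ G)^i\,\Delta_{n(\delta-1)-e-i\delta}.\qedhere
\]
\end{proof}

\section{Transfer operators and their compositions}\label{S4}

Fix $f\in\End_d(\PP^k)$ and a nondegenerate map $F$ of degree $d$ that lifts it. Every fixed point of $f^m$ has the form $[x]$ with $x\neq0$ and $F^m(x)=x$. At such a point the eigenvalues of $DF^m(x)$ are $d^m$ and the eigenvalues of $Df^m([x])$.

For each pair of integers $0\leq q',q''\leq n$ put $q=q'+q''$ and
\[
E=\textstyle\bigwedge^{q'}\C^n\otimes\bigwedge^{q''}\C^n,\qquad
A_m(x)=\bigwedge^{q'}DF^m(x)\otimes\bigwedge^{q''}DF^m(x),\qquad
W=R_q\otimes E.
\]
We view $W$ as a space of polynomial maps $\C^n\to E$, and give it the sign $(-1)^q$. Let $V$ be the direct sum of the $(n+1)^2$ spaces $W$. For $w\in\End V$, let $\str w$ be the sum of the traces of its diagonal blocks, taken with these signs. We have $\dim V\leq4^n\dim R_{2n}\leq b$, where
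\[
b=2^{5n}.
\]
This bound does not involve $d$.

Let $\cB_m=R_{n(d^m-1)}$. The product
\[
\Psi*\Phi=(\Psi\circ F^m)\,\Phi\qquad(\Phi\in\cB_m,\ \Psi\in\cB_{m'})
\]
makes $\cB=\bigoplus_{m\geq0}\cB_m$ a graded associative algebra with $\cB_0=\C$. For $\Phi\in\cB_m$ and $\eta\in W$ define
\[
L_\Phi\eta=T_{F^m}(\Phi A_m\eta),
\]
where $T_{F^m}$ acts on each coordinate. The coordinates of $\Phi A_m\eta$ have degree $n(d^m-1)+qd^m$, so $L_\Phi$ maps $W$ to itself. By Lemma \ref{T} and the chain rule,
\[
L_{\Psi*\Phi}=L_\Psi L_\Phi .
\]
Thus $L$ is a representation of $\cB$ on $V$.

\begin{proposition}\label{vanish}
Let $M\geq1$. If $\Phi\in\cB_M$ vanishes at all simple fixed points of $f^M$, then $\str L_\Phi=0$.
\end{proposition}

\begin{proof}
Put $G=F^M$. By Lemma \ref{T}, only the terms with $|\alpha|=q$ contribute to $t_G(\Phi\tr A_M)$. So this number is the trace of $L_\Phi$ on $W$. Summing over the pairs $(q',q'')$, we have $\sum(-1)^q\tr A_M=\det(DG-I)^2$. By Lemma \ref{trace},
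\[
\str L_\Phi=t_G\big(\Phi\det(DG-I)^2\big)=\sum_{G(x)=x}\mu_G(x)\,\Phi(x)\det(DG(x)-I).
\]
Every term vanishes. Indeed $\Phi(x)=0$ if $x=0$ or if $[x]$ is simple, and the determinant is zero otherwise.
\end{proof}

The next lemma produces test functions that act on polynomials of moderate degree like evaluation at a point.

\begin{lemma}\label{dec}
Let $m\geq1$ and $a\geq0$ be integers with $2b^2a\leq d^m-1$. There are a nonzero homogeneous polynomial $h$ with $\deg h\leq(d^m-1)/2$, a dense Zariski open set $X\subset\C^n$, and an algebraic subbundle $\cA$ of $X\times\End V$ with the following properties.

\textup{(i)} For $x\in X$ and $w\in\cA(x)$, there is $Q\in R_{n(d^m-1)-a}$ such that $L_{PQ}=P(x)w$ for all $P\in R_a$.

\textup{(ii)} If $\Phi\in\cB_m$ is divisible by $h$, then $L_\Phi$ lies in the linear span of the spaces $\cA(x)$, $x\in X$.
\end{lemma}

\begin{proof}
Let $B$ be the dual space of $\End V$. For $0\leq e\leq n(d^m-1)$, let $\cR_e\subset R_e\otimes B$ consist of the elements $\sum P_\alpha\otimes\beta_\alpha$ such that
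\[
\sum_\alpha\beta_\alpha(L_{P_\alpha Q})=0\qquad\text{for all }Q\in R_{n(d^m-1)-e}.
\]
Then $R_{e'}\cR_e\subset\cR_{e+e'}$. Let $\cR(x)\subset B$ be the space of values at $x$ of the elements of $\cR_a$. Let $r\leq b^2$ be the largest dimension of $\cR(x)$, and let $X$ be the set where it is attained. Define $\cA(x)\subset\End V$ to be the annihilator of $\cR(x)$.

Each $Q\in R_{n(d^m-1)-a}$ defines the linear form $P\otimes\beta\mapsto\beta(L_{PQ})$ on $R_a\otimes B$. By the definition of $\cR_a$, the forms so obtained are exactly those that vanish on $\cR_a$. For $w\in\cA(x)$, the form $P\otimes\beta\mapsto P(x)\beta(w)$ vanishes on $\cR_a$. This proves (i).

If $r=0$, then (ii) holds with $h=1$. Otherwise choose $\omega_1,\dots,\omega_r\in\cR_a$ whose values at a general point are independent, and let $h$ be a nonzero $r\times r$ minor of their coordinate matrix. Then $\deg h=ra\leq(d^m-1)/2$. Suppose that $\beta\in B$ annihilates all the spaces $\cA(x)$. Then $\beta\in\cR(x)$ for all $x\in X$. By Cramer's rule, $h\otimes\beta=\sum h_i\omega_i$ with $h_i\in R_{(r-1)a}$. Hence $h\otimes\beta\in\cR_{ra}$, which says that $\beta(L_\Phi)=0$ for all $\Phi\in\cB_m$ divisible by $h$. This proves (ii).
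\end{proof}

In order to use (ii), we pass to a subalgebra of $\cB$. Let $h\neq0$ be homogeneous with $\deg h\leq(d-1)/2$, and put
\begin{equation}\label{Cdef}
h_m=h\cdot(h\circ F)\cdots(h\circ F^{m-1}),\qquad\cC_m=\cB_m\cap h_mR,\qquad\cC=\bigoplus_{m\geq0}\cC_m,
\end{equation}
with $h_0=1$. Note that $\deg h_m\leq(d^m-1)/2$.

\begin{lemma}\label{gen}
$\cC$ is a subalgebra of $\cB$, and it is generated by $\cC_1$.
\end{lemma}

\begin{proof}
The first assertion follows from $h_{m+m'}=(h_{m'}\circ F^m)h_m$. Put $e_0=n(d-1)-\deg h$ and $e_1=n(d^m-1)-\deg h_m$. Then $\cC_{m+1}=(h_m\circ F)\,h\,R_{e_0+de_1}$. Since $e_0+d>n(d-1)$, repeated use of (\ref{Mac}) shows that $R_{e_0+de_1}$ is spanned by the products $(Q_1\circ F)Q_0$ with $Q_1\in R_{e_1}$ and $Q_0\in R_{e_0}$. So $\cC_{m+1}$ is spanned by $\cC_m*\cC_1$.
\end{proof}

\begin{lemma}\label{point}
Let $m\geq1$ and $0\leq e\leq(d^m-1)/2$, and let $x\neq0$ satisfy $h_m(x)\neq0$. There is $Q\in R_{n(d^m-1)-e}$, divisible by $h_m$, such that
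\begin{equation}\label{pt}
(L_{PQ}\eta)(F^m(x))=P(x)A_m(x)\eta(x)
\end{equation}
for all $P\in R_e$, all the spaces $W$, and all $\eta\in W$.
\end{lemma}

\begin{proof}
The coordinates of $h_mPA_m\eta$ have degree $e+\deg h_m+qd^m$, and $e+\deg h_m<d^m$. Let $Q'$ be given by Lemma \ref{repro} for $G=F^m$ and the residue $e+\deg h_m$. Take $Q=h_mQ'/h_m(x)$.
\end{proof}

\section{Separating representations by words of bounded length}\label{S5}

In this section $\cC$ is any graded algebra with $\cC_0=\C$ that is generated by $\cC_1$, and products are written by juxtaposition. All representations are irreducible and have dimension at most $b$.

A representation $\rho$ is \emph{null} if $\rho(\cC_1)=0$. For $\gamma\in\C^*$ define $\rho^\gamma(z)=\gamma^m\rho(z)$ for $z\in\cC_m$. We call $\rho'$ \emph{proportional} to $\rho$ if $\rho'\cong\rho^\gamma$ for some $\gamma$.

Let $\rho$ be a representation on $U$ that is not null. Then $\rho(\cC_1)U=U$, so $\rho(\cC_m)\neq0$ for all $m$. By Burnside's theorem $\rho(\cC)=\End U$, and the nonzero ideal $\sum_{m\geq1}\rho(\cC_m)$ is all of $\End U$. The partial sums of this series increase strictly until they become constant. Hence
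\begin{equation}\label{span}
\End U=\sum_{m=1}^{b^2}\rho(\cC_m).
\end{equation}
Let $\Lambda$ be the set of integers $1\leq m\leq2b^2+1$ such that $\tr\rho$ is not identically zero on $\cC_m$. The \emph{period} $p$ of $\rho$ is the greatest common divisor of $\Lambda$. By (\ref{span}), $\Lambda$ has an element at most $b^2$, so $p\leq b^2$. Put $K=12b^4$.

\begin{lemma}\label{Wie}
There is a grading $\End U=\bigoplus_{i\in\mathbb Z/p}B_i$ of the algebra $\End U$ such that:

\textup{(i)} the trace form pairs $B_i$ perfectly with $B_{-i}$;

\textup{(ii)} $\rho(\cC_m)\subset B_m$ for all $m$, with equality for $m\geq K$;

\textup{(iii)} $\rho^\zeta\cong\rho$ whenever $\zeta^p=1$.
\end{lemma}

\begin{proof}
Let $B_i$ be the sum of the spaces $\rho(\cC_m)$ with $1\leq m\leq b^2$ and $m\equiv i$. By the definition of $p$, we have $\tr(B_iB_j)=0$ unless $i+j\equiv0$, and $\tr(\rho(\cC_1)B_iB_j)=0$ unless $i+j+1\equiv0$. The $B_i$ span $\End U$, and the trace form is nondegenerate. It follows that their sum is direct, that (i) holds, and that $B_i$ is the orthogonal space of $\sum_{j\neq-i}B_j$. Hence $\rho(\cC_1)B_i\subset B_{i+1}$. So the $B_i$ form a grading, and $\rho(\cC_m)\subset B_m$ for all $m$. Multiplication by $\zeta^i$ on $B_i$ is an automorphism of $\End U$. It is inner, which gives (iii).

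It remains to prove the equality in (ii). Let $u=\dim U$ and $N=u^2$, and consider the Capelli polynomial
\[
\Cp(X_1,\dots,X_N;Y_0,\dots,Y_N)=\sum_{\sigma\in S_N}\operatorname{sgn}(\sigma)\,Y_0X_{\sigma(1)}Y_1\cdots X_{\sigma(N)}Y_N .
\]
Its values span $\End U$. Indeed, let the $X_\nu$ be the $N$ matrix units $e_{i_\nu j_\nu}$, and take $Y_0=e_{s i_1}$, $Y_\nu=e_{j_\nu i_{\nu+1}}$ for $0<\nu<N$, and $Y_N=e_{j_Nt}$. The value is $e_{st}$.

Let $I_m\subset\rho(\cC_m)$ be the span of the values of $\Cp$ at images of homogeneous elements whose degrees add up to $m$. By (\ref{span}) and multilinearity, the $I_m$ with $m\leq b^2(2b^2+1)$ span $\End U$. So those with $m\equiv i$ span $B_i$.

The polynomial $\Cp$ is alternating in $N=\dim\End U$ variables, and left multiplication by $\alpha$ on $\End U$ has trace $u\tr\alpha$. Therefore
\[
\sum_{\nu=1}^N\Cp(X_1,\dots,\alpha X_\nu,\dots,X_N;Y)=u\,(\tr\alpha)\Cp(X;Y).
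\]
It follows that $I_m\subset I_{m+m'}$ for every $m'\in\Lambda$.

Modulo $\min\Lambda$, every multiple of $p$ is a sum of fewer than $\min\Lambda$ elements of $\Lambda$. So every multiple of $p$ that is at least $(2b^2+1)^2$ is a sum of elements of $\Lambda$. Since $b^2(2b^2+1)+(2b^2+1)^2\leq K$, we obtain $B_m\subset I_m\subset\rho(\cC_m)$ for $m\geq K$.
\end{proof}

\begin{lemma}\label{sep}
If $\rho$ is not null and $\rho'$ is not proportional to $\rho$, there is a homogeneous $z\in\cC$ of degree at most $4K$ with $\rho'(z)=0$ and $\rho(z)\neq0$.
\end{lemma}

\begin{proof}
This is clear if $\rho'$ is null. Otherwise let $U'$, $p'$ and $B_i'$ be the space, the period and the grading of $\rho'$. Suppose that no such $z$ exists. Then:
\begin{equation}\label{imp}
\text{if }z,z'\in\cC_m,\ m\leq4K\text{ and }\rho'(z)=\rho'(z'),\text{ then }\rho(z)=\rho(z').
\end{equation}
So for $K\leq m\leq4K$ there is a linear map $\pi_m:B'_m\to\End U$ with $\pi_m\circ\rho'=\rho$ on $\cC_m$.

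Let $m_0$ be the multiple of $p'$ in $[K,K+p')$. Choose $z_0\in\cC_{m_0}$ and $z_1\in\cC_{m_0+p'}$ with $\rho'(z_0)=\rho'(z_1)=I$. By (\ref{imp}), each $\rho(z_\nu)$ commutes with $\rho(\cC_1)$, so it is a scalar $\gamma_\nu$. By (\ref{imp}) and Lemma \ref{Wie}(ii), $\rho(\cC_{K+\deg z_\nu})=\gamma_\nu\rho(\cC_K)$. Hence $\gamma_\nu\neq0$. After replacing $\rho$ by a suitable $\rho^\gamma$, we may assume $\gamma_0=\gamma_1$.

Let $K\leq m\leq2K+2p'$, and let $z\in\cC_m$ and $z'\in\cC_{m+p'}$ satisfy $\rho'(z)=\rho'(z')$. The elements $z_1z$ and $z_0z'$ have the same degree, which is at most $3K+4p'\leq4K$. By (\ref{imp}), $\rho(z)=\rho(z')$. Thus $\pi_m=\pi_{m+p'}$ in this range, and these maps together define a linear map $\pi:\End U'\to\End U$.

Representing homogeneous elements of $\End U'$ in degrees belonging to $[K,K+p')$, we see that $\pi$ is multiplicative. In particular $\pi(I)=\gamma_0I$ is a nonzero idempotent, so $\gamma_0=1$. For $\varphi\in\cC_1$ we get
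\[
\rho(\varphi)=\rho(z_0\varphi)=\pi(\rho'(z_0\varphi))=\pi(\rho'(\varphi)).
\]
Hence $\rho=\pi\circ\rho'$. So $\pi$ is an irreducible representation of the matrix algebra $\End U'$, and $\rho\cong\rho'$. This is a contradiction.
\end{proof}

\begin{proposition}\label{iso}
Let $\rho$ be a representation of period $p$ that is not null. Let $\rho_1,\dots,\rho_s$, with $s\leq b$, be representations that are not proportional to $\rho$. There is an integer $1\leq\ell<80b^5$ with the following property. If $p$ divides $\ell+m$, and $\Phi\in\cC_m$ satisfies $\rho(\Phi)\neq0$, then there is $z\in\cC_\ell$ such that
\[
\rho_1(z)=\dots=\rho_s(z)=0\qquad\text{and}\qquad\tr\rho(z\Phi)\neq0 .
\]
\end{proposition}

\begin{proof}
Let $z_i$ be given by Lemma \ref{sep} for $\rho'=\rho_i$. For nonzero $\alpha,\beta\in\End U$ we have $\alpha(\End U)\beta\neq0$. So by (\ref{span}) there are homogeneous elements $y_i$ of degree at most $b^2$ such that $z_*=z_1y_1z_2\cdots y_{s-1}z_s$ satisfies $\rho(z_*)\neq0$. If $s=0$, take $z_*=1$. Then $\rho_i(z_*)=0$ for all $i$, and $\deg z_*\leq49b^5$.

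Put $\ell=\deg z_*+2K+p<80b^5$ and
\[
Z=\sum_{i=0}^{p-1}\cC_{K+i}\,z_*\,\cC_{K+p-i}\subset\cC_\ell .
\]
By Lemma \ref{Wie}(ii), $\rho(Z)$ is the component of degree $\ell$ of the two-sided ideal generated by $\rho(z_*)$. This ideal is $\End U$, so $\rho(Z)=B_\ell$. Since $0\neq\rho(\Phi)\in B_m=B_{-\ell}$, Lemma \ref{Wie}(i) gives the required $z\in Z$.
\end{proof}

\section{Proof of the main theorem: absence of cancellation}\label{S6}

We return to the map $f$. Fix $h\neq0$ homogeneous with $\deg h\leq(d-1)/2$, and let $\cC$ be the algebra (\ref{Cdef}). By Lemma \ref{gen}, Section \ref{S5} applies to it.

Choose a composition series of each of the $\cC$-modules $W$. List the factors of all these series as $U_j=W_j/W_j'$, where $W_j'\subset W_j$ are consecutive terms. Let $\rho_j$ be the representation on $U_j$, and let $\varepsilon_j$ be the sign of the space $W$ that contains $W_j$. There are at most $b$ factors, and
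\begin{equation}\label{strsum}
\str L_\Phi=\sum_j\varepsilon_j\tr\rho_j(\Phi)\qquad(\Phi\in\cC).
\end{equation}

For $x\in\C^n$, let $W_j(x)$ and $W'_j(x)$ be the spaces of values at $x$ of the elements of $W_j$ and $W_j'$. Put $E_j(x)=W_j(x)/W_j'(x)$, and let $N_j(x)$ be the kernel of the surjection $U_j\to E_j(x)$. Let $\Omega$ be the set of $x\neq0$ at which all the $W_j(x)$ and $W'_j(x)$ have maximal dimension. It is a dense Zariski open cone, and over $\Omega$ all these spaces form algebraic vector bundles. We call $j$ \emph{essential} if $E_j(x)\neq0$ for $x\in\Omega$.

Call $x$ \emph{$m$-good} if $x\in\Omega$, $F^m(x)\in\Omega$, $h_m(x)\neq0$ and $J_{F^m}(x)\neq0$. The $m$-good points form a dense Zariski open set. For such a point, Lemma \ref{point} with $e=0$ gives $\Phi_x\in\cC_m$ with
\begin{equation}\label{Phix}
(L_{\Phi_x}\eta)(F^m(x))=A_m(x)\eta(x).
\end{equation}
Since $W_j$ and $W_j'$ are submodules and $A_m(x)$ is invertible, it follows that
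\begin{equation}\label{inv}
A_m(x)W_j(x)=W_j(F^m(x)),\qquad A_m(x)W'_j(x)=W'_j(F^m(x)).
\end{equation}

We divide the argument into two parts.

\medskip\noindent\textbf{Part 1. The bundle $N_j$ is determined by the representation $\rho_j$.}

\begin{lemma}\label{intr}
Let $P_\alpha\in R_e$ and $u_\alpha\in U_j$, and put $u(x)=\sum P_\alpha(x)u_\alpha$.

\textup{(i)} Suppose that $m\geq 1$, that $e\leq(d^m-1)/2$, and that $\sum\rho_j(P_\alpha Q)u_\alpha=0$ for all $Q\in R_{n(d^m-1)-e}$ divisible by $h_m$. Then $u(x)\in N_j(x)$ for all $x\in\Omega$.

\textup{(ii)} Suppose that $u(x)\in N_j(x)$ for all $x\in\Omega$. Then there is a homogeneous $P\neq0$ such that $\sum\rho_j(PP_\alpha Q)u_\alpha=0$ for all $m\geq1$ and all $Q\in R_{n(d^m-1)-e-\deg P}$ divisible by $h_m$.
\end{lemma}

\begin{proof}
Choose $\eta_\alpha\in W_j$ representing $u_\alpha$, and put $\eta=\sum P_\alpha\eta_\alpha$. Then $u(x)\in N_j(x)$ if and only if $\eta(x)\in W'_j(x)$.

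(i) Let $x$ be $m$-good, and take $Q$ from Lemma \ref{point}. By hypothesis $\sum L_{P_\alpha Q}\eta_\alpha\in W_j'$. Evaluating at $F^m(x)$ and using (\ref{pt}), we get $A_m(x)\eta(x)\in W_j'(F^m(x))$. By (\ref{inv}), $\eta(x)\in W'_j(x)$. This holds on a dense set, and hence on $\Omega$.

(ii) By Cramer's rule there is a homogeneous $P\neq0$ with $P\eta=\sum P'_\beta\eta'_\beta$, where $\eta_\beta'\in W'_j$ and $P'_\beta\in R_{e+\deg P}$. Then $P'_\beta Q\in\cC_m$, and
\[
\sum_\alpha L_{PP_\alpha Q}\eta_\alpha=T_{F^m}(QA_mP\eta)=\sum_\beta L_{P'_\beta Q}\eta'_\beta\in W'_j.\qedhere
\]
\end{proof}

\begin{corollary}\label{ess}
\textup{(a)} Let $j$ be essential, let $m\geq1$, and let $P\neq0$ be homogeneous of degree at most $(d^m-1)/2$. Then $\rho_j(\Phi)\neq0$ for some $\Phi\in\cC_m$ divisible by $P$. In particular $\rho_j$ is not null.

\textup{(b)} If $\theta:U_j\to U_i$ is an isomorphism from $\rho_j^\gamma$ to $\rho_i$, then $\theta N_j(x)=N_i(x)$ for all $x\in\Omega$. In particular $i$ is essential if and only if $j$ is.
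\end{corollary}

\begin{proof}
(a) Otherwise Lemma \ref{intr}(i) applies to $P(x)u$ for every $u\in U_j$. This gives $N_j(x)=U_j$ at a general point, so $j$ is not essential.

(b) Let $u$ be a homogeneous polynomial section of $N_j$, and take $P$ from Lemma \ref{intr}(ii). The relations given there are homogeneous for the grading of $\cC$, so they also hold for $\rho_i$ and the vectors $\theta u_\alpha$. Apply Lemma \ref{intr}(i) to $P\,\theta u$, with $m$ large. We find that $\theta u$ is a section of $N_i$.

Polynomial sections span the general fibre of $N_j$. Their homogeneous components are again sections, because $N_j(tx)=N_j(x)$. Hence $\theta N_j(x)\subset N_i(x)$ at a general point, and so on $\Omega$. The reverse inclusion follows by symmetry.
\end{proof}

\noindent\textbf{Part 2. Passing from a large period $m$ to the given period $M$.}

\smallskip
Divide the essential indices into classes according to proportionality of the $\rho_j$. By Corollary \ref{ess}(b), each class contains all factors proportional to its members. In each class $I$ choose a representative $j(I)$, and choose numbers $\gamma_i$ with $\rho_i\cong\rho_{j(I)}^{\gamma_i}$ for $i\in I$. Let $p(I)$ be the period of $\rho_{j(I)}$.

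\begin{proposition}\label{nocancel}
For every $M\geq1$ there is a class $I$ such that $p(I)$ divides $M$ and
\[
\sum_{i\in I}\varepsilon_i\gamma_i^M\neq0 .
\]
\end{proposition}

\begin{proof}
Let $\Gamma\subset\C^*$ be the group generated by all the $\gamma_i$ and all the $p(I)$-th roots of unity. It is finitely generated. Let $N$ be the order of its torsion subgroup.

Choose a hypersurface $H\subset\PP^k$ whose cone contains the zeros of $h$ and the complement of $\Omega$. By Theorem \ref{BD} and Lemma \ref{Bez}, for every large $m$ the map $f^m$ has a repelling fixed point whose orbit misses $H$. Fix such an $m$ with
\[
m\equiv M\pmod N,
\]
and lift the point to $x\neq0$ with $F^m(x)=x$. The eigenvalues $\lambda_1,\dots,\lambda_n$ of $DF^m(x)$ all have modulus greater than $1$, and $x$ is $m$-good.

By (\ref{inv}), $A_m(x)$ acts on each $E_i(x)$. Let $\Sigma_i$ be the multiset of its eigenvalues there, which is empty if $i$ is not essential. By (\ref{Phix}), this action is the one induced by $\rho_i(\Phi_x)$ on $U_i/N_i(x)$. So Corollary \ref{ess}(b) and Lemma \ref{Wie}(iii) give
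\begin{equation}\label{spec}
\Sigma_i=\gamma_i^m\Sigma_{j(I)}\quad(i\in I),\qquad\qquad\Sigma_{j(I)}=\zeta^m\Sigma_{j(I)}\quad(\zeta^{p(I)}=1).
\end{equation}

We now construct a group homomorphism $\chi:\C^*\to\C^*$ such that
\begin{equation}\label{chi}
|\chi(\lambda)|=|\lambda|^{M/m}\quad(\lambda\in\C^*),\qquad\qquad\chi(\gamma^m)=\gamma^M\quad(\gamma\in\Gamma).
\end{equation}
If $\gamma\in\Gamma$ and $\gamma^m=1$, then $\gamma^N=1$, and so $\gamma^M=1$. Hence $\gamma^m\mapsto(\gamma/|\gamma|)^M$ is a well defined homomorphism from a subgroup of $\C^*$ to the unit circle. The circle is a divisible group, so this extends to a homomorphism $\chi_1$ from $\C^*$ to the circle. Put $\chi(\lambda)=|\lambda|^{M/m}\chi_1(\lambda)$. No continuity of $\chi$ is needed.

Let $s_i=\sum_{\lambda\in\Sigma_i}\chi(\lambda)$. Since $x\neq0$, the values at $x$ of the elements of $W$ fill $E$. So the multisets $\Sigma_i$ belonging to one space $W$ together make up the spectrum of $A_m(x)$ on $E$. This spectrum consists of the products of $q'$ of the $\lambda_\nu$ with distinct indices and $q''$ of the $\lambda_\nu$ with distinct indices. As $\chi$ is multiplicative,
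\[
\sum_i\varepsilon_is_i=\prod_{\nu=1}^n\big(1-\chi(\lambda_\nu)\big)^2 .
\]
The product is nonzero, because $|\chi(\lambda_\nu)|>1$ for all $\nu$. On the other hand, by (\ref{spec}) and (\ref{chi}),
\[
\sum_i\varepsilon_is_i=\sum_I s_{j(I)}\sum_{i\in I}\varepsilon_i\gamma_i^M .
\]
So there is a class $I$ for which both $s_{j(I)}$ and the inner sum are nonzero. By (\ref{spec}) and (\ref{chi}) again, $s_{j(I)}=\zeta^Ms_{j(I)}$ for every $p(I)$-th root of unity $\zeta$. Hence $p(I)$ divides $M$.
\end{proof}

\section{Proof of the main theorem: counting the periodic points}\label{S7}

Let $f\in\End_d(\PP^k)$ and $M\geq M_0=2^{32n}$. Let $S\subset\PP^k$ be the set of simple fixed points of $f^M$.

\medskip\noindent\textbf{Part 1. A supertrace that does not vanish.}

\smallskip
Put $a=\lfloor(d-1)/2b^2\rfloor$. Lemma \ref{dec}, for the first iterate and this $a$, gives $h$, $X$ and $\cA$. We apply Section \ref{S6} with this $h$. Let $I$ be a class given by Proposition \ref{nocancel}, and put $\rho=\rho_{j(I)}$. Let $\ell<80b^5$ be given by Proposition \ref{iso} for $\rho$ and the factors $\rho_i$ with $i\notin I$.

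Put $m=M-\ell$, which is positive, and $a'=\lfloor(d^m-1)/2b^2\rfloor$. Lemma \ref{dec}, for $m$ and $a'$, gives $h'$, $X'$ and $\cA'$.

By Corollary \ref{ess}(a) there is $\Phi\in\cC_m$, divisible by $h'$, with $\rho(\Phi)\neq0$. The period of $\rho$ divides $M=\ell+m$. So Proposition \ref{iso} gives $z\in\cC_\ell$ with $\rho_i(z)=0$ for $i\notin I$ and $\tr\rho(z*\Phi)\neq0$. By (\ref{strsum}),
\[
\str(L_zL_\Phi)=\Big(\sum_{i\in I}\varepsilon_i\gamma_i^M\Big)\tr\rho(z*\Phi)\neq0 .
\]

By Lemma \ref{gen}, $z$ is a sum of products of $\ell$ elements of $\cC_1$, and each of these is divisible by $h$. By Lemma \ref{dec}(ii) and multilinearity, there are points $\xi_0\in X'$ and $\xi_1,\dots,\xi_\ell\in X$, and operators $w_0\in\cA'(\xi_0)$ and $w_i\in\cA(\xi_i)$ for $1\leq i\leq\ell$, such that
\begin{equation}\label{nz}
\str(w_\ell\cdots w_1w_0)\neq0 .
\end{equation}
Let $Y\subset X'\times X^\ell$ be the set of all tuples $(\xi_0,\dots,\xi_\ell)$ for which such operators exist. Since $\cA$ and $\cA'$ are algebraic subbundles, $Y$ is Zariski open. It is nonempty, so it is dense in $(\C^n)^{\ell+1}$.

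\medskip\noindent\textbf{Part 2. A lower bound for $\#S$.}

\smallskip
Regard $P\in R_{a'}\otimes R_a^{\otimes\ell}$ as a polynomial on $(\C^n)^{\ell+1}$, and put
\[
\widetilde P(x)=P\big(x,F^m(x),F^{m+1}(x),\dots,F^{M-1}(x)\big).
\]
This is a homogeneous polynomial in $x$. We claim that $P=0$ if $\widetilde P$ vanishes on $S$.

Let $(\xi_0,\dots,\xi_\ell)\in Y$, and choose $w_0,\dots,w_\ell$ satisfying (\ref{nz}). Let $Q_i$ be the polynomial that Lemma \ref{dec}(i) attaches to $\xi_i$ and $w_i$. Put
\[
\Psi=\widetilde P\cdot Q_0\cdot\prod_{i=1}^\ell Q_i\circ F^{m+i-1}\in\cB_M .
\]
If $P=P_0\otimes\dots\otimes P_\ell$, then $\Psi=(P_\ell Q_\ell)*\dots*(P_0Q_0)$. Hence
\[
L_\Psi=P(\xi_0,\dots,\xi_\ell)\,w_\ell\cdots w_1w_0 ,
\]
and by linearity this holds for every $P$. If $\widetilde P$ vanishes on $S$, then $\str L_\Psi=0$ by Proposition \ref{vanish}. By (\ref{nz}), $P(\xi_0,\dots,\xi_\ell)=0$. Since $Y$ is dense, the claim follows.

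Each point of $S$ imposes one linear condition on $P$. So the claim gives $\#S\geq\dim R_{a'}\,(\dim R_a)^\ell$. Now $\dim R_e\geq(e+1)^k/k!$, while $a+1\geq d/2b^2$ and $a'+1\geq d^m/2b^2$. Therefore
\[
\#S\geq\big(k!\,(2b^2)^k\big)^{-\ell-1}d^{kM}.
\]
We have $k!\,(2b^2)^k\leq2^{12nk}$ and $\ell+1\leq80\cdot2^{25n}$. Also $960n\leq2^{6n}$ for $n\geq2$. With $M_1=2^{31n}$ we conclude that
\begin{equation}\label{S}
\#S\geq2^{-kM_1}d^{kM}.
\end{equation}

\noindent\textbf{Part 3. Removing the smaller periods.}

\smallskip
By (\ref{count}), the number of points whose period is a proper divisor of $M$ is at most
\[
\sum_{1\leq i\leq M/2}2d^{ki}\leq4d^{kM/2}.
\]
Since $M\geq M_0\geq4M_1$, we have $d^{kM/2}\geq2^{kM_1+3}$. So this number is at most half of the right side of (\ref{S}). The remaining points of $S$ are simple and have period $M$, and there are at least
\[
2^{-kM_1-1}d^{kM}\geq2^{-kM_0}d^{kM}=c\,d^{kM}
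\]
of them. This proves Theorem \ref{Main}. \qed

\begin{proof}[Proof of Corollary \ref{C1}]
By Lemma \ref{Bez}, at most $M\cdot\deg H\cdot2^{k-1}d^{(k-1)M}\leq\frac c2d^{kM}$ of the points given by Theorem \ref{Main} have an orbit that meets $H$. For the last assertion take $H$ to be the hyperplane at infinity, and note that $2^{-k}c\,2^M\geq M$ when $M\geq(k+1)M_0$.
\end{proof}

\end{document}
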